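\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath, amsthm, amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\HLG}{HLG}
\DeclareMathOperator{\CLG}{CLG}
\DeclareMathOperator{\SFH}{SFH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\newcommand{\HFKh}{\widehat{\mathrm{HFK}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Tt}{\widetilde{\mathbb{T}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\rr}{\mathsf{r}}
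\newcommand{\bb}{\mathsf{b}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\title[A Floer homology for the Links--Gould invariants]{Grid diagrams and a
  Floer homology for the Links--Gould invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We categorify the Links--Gould invariant of knots, and more generally the
  quantum $\mathfrak{sl}(2|1)$ invariant of each family of typical modules.
  The resulting triply graded homology is defined from a grid diagram, by
  counting holomorphic disks that avoid a divisor in the symmetric product of
  a branched double cover. It admits a spectral sequence to the tensor square
  of knot Floer homology, and so detects the unknot.
\end{abstract}
\maketitle

\section{Introduction}

\emph{Knot Floer homology} \cite{OS04a, Ras03} assigns to a knot $K \subset
S^3$ a bi-graded vector space $\HFKh (K)$, which can be computed from a
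\emph{grid diagram} \cite{MOS09, MOST07}. Its Euler characteristic is the
Alexander polynomial $\Delta_K$, the quantum invariant of the Lie superalgebra
$\mathfrak{gl}(1|1)$. Manolescu shows in \cite{Man07} that it has an
unoriented skein exact triangle, just as Khovanov homology and the Heegaard
Floer homology of the branched double cover do, and Wong obtains this triangle
from grid diagrams, and over $\Z$, in \cite{Won17}. These results place $\HFKh$
alongside the quantum link homologies. They also expose its limits: on a
quasi-alternating knot, it is determined by $\Delta_K$ and the signature
\cite{MO08, Won17}.

Khovanov homology is the first member of a family that covers all simple Lie
algebras and their representations \cite{KR08, Web17}. One would like a
similar family that begins with knot Floer homology. The next superalgebra is
$\mathfrak{sl}(2|1)$. For each $n \geq 1$, it has a family of simple modules of
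dimension $4n$, depending on a complex parameter $a$; every typical module
belongs to one of these. The associated knot invariant $\LG_n (K)$ is a Laurent
polynomial in $q$ and $p = q^a$. (Our conventions are given in
Section~\ref{sec:euler}.) For $n = 1$, it is the \emph{Links--Gould invariant}
\cite{LG92}, usually written in the variables $t_0 = p^2$ and $t_1 = q^{-2}
p^{-2}$. It bounds the genus of $K$ \cite{KoT23}, and is related to $\Delta_K$
as follows \cite{Ish06}.

\begin{thm}[Ishii]
  \label{thm:ishii}
  At $q = 1$, the polynomial $\LG_1 (K)$ equals $\Delta_K (p^2)^2$.
\end{thm}

To our knowledge, no knot homology with Euler characteristic $\LG_n$ has been
constructed for any $n$. Our aim here is to construct one for every $n$. There
are three results.

First, we associate to a grid diagram of $K$ a Floer complex with three
gradings $i, j, d$, whose homology we denote by $\HLG_n (K)$.

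\begin{thm}
  \label{thm:main}
  The finite-dimensional $\F$-vector space $\HLG_n (K) = \bigoplus
  \HLG_n^{i,j,d} (K)$ is an invariant of the oriented knot $K$, up to an even
  shift in $d$, and
  \[
    \sum_{i,j,d} (-1)^d \, q^i p^j \dim \HLG_n^{i,j,d} (K) = \LG_n (K).
  \]
\end{thm}

Second, Theorem~\ref{thm:ishii} lifts to homology, for all $n$. Write $\HFKh
(K, A)$ for the summand in Alexander grading $A$.

\begin{thm}
  \label{thm:ss}
  For each $j$, there is a spectral sequence from $\bigoplus_{i,d}
  \HLG_n^{i,j,d} (K)$ that converges to
  \[
    \bigoplus_{2n (A + A') = j} \HFKh (K, A) \otimes \HFKh (K, A').
  \]
\end{thm}

Third, knot Floer homology detects the genus $g (K)$ \cite{OS04c}, which gives
the following consequence.

\begin{cor}
  \label{cor:main}
  We have $\dim \HLG_n (K) \geq (\dim \HFKh (K))^2$, and $\HLG_n (K)$ is
  non-zero in the gradings $j = \pm 4n \, g (K)$. It is one-dimensional if and
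  only if $K$ is the unknot.
\end{cor}

The new homology is not determined by $\HFKh$. For example, suitably chosen
mirror images of the alternating knots $7_4$ and $9_2$ have the same knot Floer
homology, whereas $\LG_1$ distinguishes all prime knots with at most ten
crossings \cite{DW00}. We treat only knots, and only coefficients in $\F$. We
do not prove that $\HLG_n (K)$ vanishes for $|j| > 4n \, g (K)$, and we do not
give a combinatorial formula for the differential.

The construction combines three earlier ideas. Grigsby and Wehrli \cite{GW10}
study the double cover branched along $2n$ parallel copies of a long knot, and
identify its sutured Floer homology with $\HFKh (K) \otimes \HFKh (K)$. For
covers branched along closed links, the Heegaard Floer complex is filtered by
intersection with the \emph{anti-diagonal}; this is due to Manolescu
\cite{Man06} and Seidel and Smith \cite{SS10}, and is developed by Tweedy
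\cite{Twe14}. Our complex is a summand of the associated graded complex of this
filtration, for the manifolds of \cite{GW10}. Its Euler characteristic is
computed by realising quantum group modules in the twisted homology of
configuration spaces, as in \cite{Law90, FW91, Big02, Mar22}. The new
ingredient is that the two sheets of the cover behave as the two odd simple
roots of $\mathfrak{sl}(2|1)$. The local system that expresses this is related
to the Heisenberg local systems of \cite{BPS21}. We also mention that Khovanov
\cite{Kho14} categorifies one half of quantum $\mathfrak{gl}(1|2)$, and that
Aganagic, LePage and Rap\v{c}\'ak \cite{ALR23} propose Floer theories for
superalgebras with minuscule representations.

We define the Floer complex and the grading $d$ in Section~\ref{sec:grid}, and
the gradings $i$ and $j$ in Section~\ref{sec:gradings}. Invariance is proven in
Section~\ref{sec:invariance}. We then compute the Euler characteristic in
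Section~\ref{sec:euler}, and construct the spectral sequence in
Section~\ref{sec:ss}.

\section{Grid diagrams and branched double covers}
\label{sec:grid}

We use the standard properties of Heegaard Floer homology \cite{OS04b} and of
sutured Floer homology \cite{Juh06}, always over $\F$.

A \emph{bridge diagram} consists of $2m + 1$ points in the interior of a disk
$Q \subset \C$, where $m \geq 1$, together with $m$ disjoint $\alpha$-arcs and
$m$ disjoint $\beta$-arcs. The arcs meet the points only at their ends, and
join them in a single chain, along which the two kinds of arc alternate. An
$\alpha$-arc may cross a $\beta$-arc. One end of the chain lies on no
$\alpha$-arc, and is called \emph{$\alpha$-free}; the other is
\emph{$\beta$-free}. Push the $\alpha$-arcs below $Q$ and the $\beta$-arcs
above it, and extend the $\alpha$-free end vertically downwards and the
$\beta$-free end vertically upwards. This gives a long knot in $Q \times [-1,
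1]$, oriented upwards; let $K$ be its closure. The diagram is \emph{exposed} if
the $\alpha$-free end can be joined to $\partial Q$ without crossing any arc.

A planar grid diagram of $K$ gives an exposed bridge diagram. The horizontal
segments are the $\alpha$-arcs and the vertical segments are the $\beta$-arcs,
except that we delete the top horizontal segment and one of the two adjacent
vertical segments, chosen according to the orientation of $K$.

Fix $n \geq 1$. To form a \emph{cable} $\cD$ of a bridge diagram, replace each
point by a small disk containing $n$ disjoint segments along a diameter, called
\emph{slits}, and replace each arc by a bundle of $n$ parallel \emph{ribbons}.
A ribbon is an embedded rectangle whose short sides are slits, and which meets
no other slit. Ribbons of the same kind are disjoint. We allow any number of
half twists where two bundles, or two ribbons, meet. The long sides of the
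ribbons are the $\alpha$- and $\beta$-arcs of $\cD$; there are $k = 2nm$ of
each. The slits and ribbons form $n$ chains. A slit is \emph{positive} if it is
an even number of steps from the ends of its chain, and \emph{negative}
otherwise.

Take a \emph{red} and a \emph{blue} copy of $Q$, cut both along the slits, and
glue them crosswise. The result is the double cover
\[
  \Sigma = \{ (x, y) \in Q \times \C \mid y^2 = f (x) \},
\]
where $f$ is a polynomial whose roots are the ends of the slits. Let $\iota$ be
the covering involution. Each slit lifts to a circle, which we call its
\emph{waist}. The arcs of $\cD$ lift to circles as well, and these form a
sutured Heegaard diagram for the double cover $M$ of $Q \times [-1, 1]$,
branched along $2n$ parallel copies of the long knot, with sutures $\partial
\Sigma$. A periodic domain $P$ of any collection of lifted arcs satisfies
$\iota P = -P$, because $P + \iota P$ has no boundary and vanishes near
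$\partial \Sigma$. Hence all our diagrams are admissible.

Let $\T_\alpha, \T_\beta \subset \Sym^k (\Sigma)$ be the usual tori. The
\emph{anti-diagonal} is the divisor
\[
  \nabla = \{ w + \iota w + D \mid w \in \Sigma, \ D \in \Sym^{k-2} (\Sigma)
  \}.
\]
It misses both tori, since arcs of the same kind are disjoint in $Q$. Every
Whitney disk or polygon $\phi$ therefore has an intersection number $\nabla
(\phi)$. As in \cite{Twe14}, we use only almost complex structures that are
standard near $\nabla$. This does not affect transversality, since $\nabla$ is
away from the tori, and it ensures that $\nabla (\phi) \geq 0$ whenever $\phi$
has a holomorphic representative. The differential of the sutured Floer complex
can thus be written
\[
  \partial = \partial_0 + \partial_1 + \dotsb,
\]
where $\partial_\ell$ counts disks with $\nabla (\phi) = \ell$. In particular,
$\partial_0^2 = 0$. In the same way, every identity between counts of polygons
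restricts to an identity between counts of those with $\nabla (\phi) = 0$.

\begin{lem}
  \label{lem:d}
  There is a relative $\Z$-grading $d$ on $\T_\alpha \cap \T_\beta$, whose
  parity is the local intersection sign, such that for all $\phi \in \pi_2 (\x,
  \y)$,
  \[
    d (\x) - d (\y) = \ind (\phi) + 2 \nabla (\phi).
  \]
\end{lem}

\begin{proof}
  Following \cite{Man06}, consider the form
  \[
    \Omega = \prod_{u < v} (x_u - x_v) \cdot \frac{dx_1}{y_1} \wedge \dotsb
    \wedge \frac{dx_k}{y_k}
  \]
  on $\Sigma^k$. It descends to a holomorphic form on $\Sym^k (\Sigma)$, with
  zero divisor $\nabla$. The phase of $\Omega^2$ on $\T_\alpha$ is invariant
  under $\iota$ in each factor. It is therefore a function on the product of
  the $\alpha$-arcs, and lifts to $\mathbb{R}$; similarly for $\T_\beta$. So
  the tori are graded in the complement of $\nabla$ in the sense of
  \cite{Sei00}, and we let $d$ be the resulting grading. The formula follows by
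  computing the Maslov index with the section $\phi^* \Omega$, which has
  $\nabla (\phi)$ zeros counted with sign.
\end{proof}

\section{The quantum gradings}
\label{sec:gradings}

A \emph{weight} is a complex linear combination of two symbols $\rr$ and $\bb$.
We equip the weights with the symmetric bilinear form
\[
  (\rr, \rr) = (\bb, \bb) = 0, \qquad (\rr, \bb) = -1,
\]
and set $\lambda (c) = (1 + c) \rr - c \, \bb$. Then
\begin{equation}
  \label{eqn:weights}
  (\lambda (c), \rr) = c, \qquad (\lambda (c), \bb) = -1 - c, \qquad \lambda
  (c) - \rr = \lambda (c - 1) - \bb.
\end{equation}
Write $q^z = e^{hz}$, and fix $h, a \in \C$ such that $q$, $p = q^a$ and
$q^{a^2}$ are algebraically independent.

We assign to each slit a \emph{charge} $c$, which lies in $a + \Z$ if the slit
is positive and in $-a + \Z$ if it is negative. Let $\overline{Y}_k$ be the
covering space of $\Sym^k (\Sigma)$ that consists of configurations together
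with charges, where the charge of a slit drops by one whenever a point passes
through it from the red sheet to the blue sheet. The group $\Z^N$ acts by deck
transformations, $N$ being the number of slits. Let $Y_k \subset
\overline{Y}_k$ be the complement of the preimage of $\nabla$.

We refer to points and slits as \emph{objects}. A red point has weight $-\rr$,
a blue point has weight $-\bb$, and a slit of charge $c$ has weight $\lambda
(c)$. By \eqref{eqn:weights}, total weight is conserved when a point passes
through a slit.

\begin{lem}
  \label{lem:local}
  There is a rank one complex local system $\cL$ on $Y_k$ with holonomy $q^2$
  when a red point travels anticlockwise around a blue point, and $q^{2c}$ when
  it travels anticlockwise around a slit of charge $c$, enclosing nothing else
  in either case. For $k \geq 2$, it is unique up to isomorphism.
\end{lem}

\begin{proof}
  For $k \geq 2$ we have $\pi_1 (\Sym^k (\Sigma)) = H_1 (\Sigma)$. The
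  fundamental group of a component of $\overline{Y}_k$ consists of the classes
  that have zero intersection with every waist, and these are spanned by the
  waists. Removing $\nabla$ adds only its meridians. This proves uniqueness.

  For existence, apply a diffeomorphism so that $Q$ is a rectangle and the
  slits are vertical. We trivialise $\cL$ wherever all objects have distinct
  horizontal coordinates. When two objects of weights $\mu$ and $\nu$ exchange
  their horizontal order, one passing above the other, we multiply by
  \begin{equation}
    \label{eqn:rule}
    q^{-(\mu, \nu)} \text{ if they turn anticlockwise}, \qquad q^{(\mu, \nu)}
    \text{ if they turn clockwise}.
  \end{equation}
  When a point passes through a slit, we multiply by $1$. We must check that
  the holonomy around each stratum of codimension two is trivial. This is clear
  for two unrelated events, and for three disjoint objects on one vertical
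  line. There are four other cases.
  \begin{enumerate}
    \item A point lies on a slit, and a third object lies above or below. The
      third object passes both of the others, either before or after the point
      goes through the slit. The factors agree, by conservation of weight.
    \item Two points lie on the same slit. They exchange order either on its
      left or on its right. The factors agree, because the bilinear form is
      invariant under interchanging $\rr$ and $\bb$.
    \item Two points of the same colour collide. The holonomy is trivial, as
      $(\rr, \rr) = (\bb, \bb) = 0$.
    \item A point lies at a branch point. A small loop in $\Sigma$ passes
      around the end of the slit once in the red sheet, when the charge is $c$,
      and once in the blue sheet, when it is $c - 1$. By \eqref{eqn:weights},
      the factors are $q^c$ and $q^{-c}$. \qedhere
  \end{enumerate}
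\end{proof}

\begin{rmk}
  \label{rmk:moving}
  The same construction and the same checks apply when the slits are allowed to
  move, provided that they stay vertical and disjoint.
\end{rmk}

Over a point of $\T_\alpha$, each $\alpha$-ribbon carries two slits and two
points. The sum of their weights is the \emph{weight of the ribbon}.

\begin{lem}
  \label{lem:lift}
  A component of the preimage of $\T_\alpha$ in $Y_k$ is determined by the
  weights of the $\alpha$-ribbons and the charges of the $\alpha$-free slits.
  The local system $\cL$ is trivial on it if and only if every $\alpha$-ribbon
  has weight zero. The same holds for $\T_\beta$.
\end{lem}

\begin{proof}
  We may assume that the $\alpha$-ribbons are horizontal and lie side by side.
  Let the left and right slits of a ribbon have charges $c$ and $c'$. Moving a
  point around either of its two circles changes $(c, c')$ by $\pm (1, -1)$.
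  This proves the first statement, and shows that the fundamental group of a
  component has one generator for each ribbon. To describe it, start with a red
  point on the upper arc, slightly to the left of a blue point on the lower
  arc. Move both through the branch points on the left, then through those on
  the right, and then back.

  On the left, push the upper point over the slit and back through it; this
  contributes $q^c$. Then push the lower point under the slit, whose charge is
  now $c - 1$, and back through it; this contributes $q^c$ again. The two
  points exchange order twice, once with different colours, which contributes
  $q$. The right slit is treated by rotating the picture through $\pi$. The
  holonomy is therefore $q^{2 (1 + c + c')}$, while the weight of the ribbon is
  \[
    \lambda (c) + \lambda (c') - \rr - \bb = (1 + c + c') (\rr - \bb).
    \qedhere
  \]
\end{proof}

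Let $\Tt_\alpha$ be the component on which all $\alpha$-ribbons have weight
zero and all $\alpha$-free slits have charge $a$, and let $\theta_\alpha$ be a
non-zero flat section of $\cL$ over it. Define $\Tt_\beta$ and $\theta_\beta$
similarly. The stabiliser $\Lambda_\alpha \subset \Z^N$ of $\Tt_\alpha$ is
spanned by the differences of the basis vectors at the two ends of each
$\alpha$-ribbon, and likewise for $\Lambda_\beta$. Since the ribbons form
chains,
\begin{equation}
  \label{eqn:lattices}
  \Lambda_\alpha \cap \Lambda_\beta = 0, \qquad \Lambda_\alpha + \Lambda_\beta
  = \{ \text{vectors with sum zero on each chain} \}.
\end{equation}

We say that $\x \in \T_\alpha \cap \T_\beta$ is \emph{balanced} if it has a
lift in $\Tt_\alpha \cap \Tt_\beta$. By \eqref{eqn:lattices}, such a lift is
unique. (When $n = 1$, every generator is balanced, since both lifted tori have
total weight $\lambda (a)$.) All holonomies of $\cL$ are monomials in $q$ and
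$p$. We can therefore define relative $\Z$-gradings $i$ and $j$ on balanced
generators by writing
\[
  \theta_\alpha / \theta_\beta = \text{constant} \cdot q^{i (\x)} p^{j (\x)}
  \quad \text{at the lift of } \x.
\]

\begin{lem}
  \label{lem:ij}
  Let $\x$ be balanced, and let $\phi \in \pi_2 (\x, \y)$. Then $\y$ is
  balanced, $j (\x) = j (\y)$, and $i (\x) - i (\y) = \pm 2 \nabla (\phi)$,
  where the sign depends only on orientation conventions.
\end{lem}

\begin{proof}
  Lift $\phi$ to $\overline{Y}_k$, starting at the lift of $\x$. Its boundary
  lies in $\Tt_\alpha \cup \Tt_\beta$, so its other corner is the required lift
  of $\y$. The holonomy around the boundary is $q^{2 \nabla (\phi)}$.
\end{proof}

\begin{defn}
  The complex $\CLG_n (\cD)$ is the $\F$-vector space spanned by the balanced
  generators, with differential $\partial_0$. Its homology is $\HLG_n (\cD)$.
\end{defn}

By Lemmas~\ref{lem:d} and \ref{lem:ij}, the differential preserves $i$ and $j$,
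and lowers $d$ by one.

\section{Invariance}
\label{sec:invariance}

In this section, all three gradings are relative.

\begin{prop}
  \label{prop:invariance}
  If $\cD$ is a cable of an exposed bridge diagram of $K$, then $\HLG_n (\cD)$
  depends only on $K$ and $n$.
\end{prop}

A \emph{passing move} replaces an $\alpha$-arc $e$ by an arc $e'$ with the same
ends, where $e \cup e'$ bounds a disk that contains one other $\alpha$-arc and
no further $\alpha$-arcs or branch points; similarly for $\beta$-arcs. Two
systems of arcs that describe the same trivial tangle are related by isotopies
and passing moves \cite{Hil75, Bir76}.

\begin{lem}
  \label{lem:passing}
  Orientation-preserving diffeomorphisms of $Q$ do not change $\HLG_n (\cD)$.
  Two cables have the same homology if their $\alpha$-arcs are related by
  isotopies and passing moves away from the $\alpha$-free slits; similarly for
  $\beta$-arcs.
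\end{lem}

\begin{proof}
  A diffeomorphism preserves $\cL$, by the uniqueness in Lemma~\ref{lem:local}.
  It changes the complex structure through a family for which $\iota$ is
  holomorphic. An isotopy of arcs moves a torus in the complement of $\nabla$,
  and carries its lift and flat section along. In both cases, the usual
  continuation maps, restricted to $\nabla (\phi) = 0$, are graded homotopy
  equivalences.

  Now let $\alpha'$ be obtained from $\alpha$ by a passing move, where each
  unaffected arc is pushed off itself with its ends fixed. Let $\alpha''$ be
  such a push-off of $\alpha$. Corresponding circles of $\alpha$ and $\alpha'$
  meet in two branch points. For a push-off, these points are joined by two
  thin bigons, which miss $\nabla$. For $e$ and $e'$, they are joined by two
  annuli $R^\pm$, the lifts of the region between $e \cup e'$ and the enclosed
  arc; each has index one. As $x_1$ travels around $e \cup e'$, with $x_2$ on
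  the enclosed arc, the factor $(x_1 - x_2)^2$ in $\Omega^2$ makes two more
  turns than it would for a thin bigon, and the factor $1 / f (x_1)$ makes two
  fewer. Hence $d$ drops by one along $R^\pm$, and $\nabla (R^\pm) = 0$ by
  Lemma~\ref{lem:d}.

  These domains generate all classes of Whitney disks between $\T_\alpha$ and
  $\T_{\alpha'}$, so all such classes have $\nabla (\phi) = 0$. Perturb the
  circles slightly to remove triple points. Any class of triangles for
  $(\alpha, \alpha', \alpha'')$ differs from a product of small triangles by
  Whitney disks, so it too has $\nabla (\phi) = 0$.

  Each loop in $\T_{\alpha'}$ is joined to a loop in $\T_\alpha$ by a periodic
  class, and conversely. It follows, as in Lemma~\ref{lem:ij}, that a lift of
  $\T_\alpha$ with a flat section determines a lift of $\T_{\alpha'}$ with a
  flat section, the two sections agreeing at all points of intersection. Let
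  $\Theta, \Theta', \Theta''$ be the top generators for $(\alpha', \alpha)$,
  $(\alpha'', \alpha')$ and $(\alpha'', \alpha)$. Counting triangles with a
  corner at $\Theta$ and with $\nabla (\phi) = 0$ gives a chain map between the
  complexes defined by these lifts, which respects $i$, $j$ and $d$.

  On $\Sigma$, a passing move is a pair of handleslides, so the product of
  $\Theta'$ and $\Theta$ is $\Theta''$ \cite[Section~9]{OS04b}. We have seen
  that every triangle in this product has $\nabla (\phi) = 0$. By
  associativity, the composite of the maps given by $\Theta$ and $\Theta'$ is
  homotopic to the map given by $\Theta''$. The latter is an isomorphism, since
  its terms of least area form the nearest point map. Thus the map given by
  $\Theta$ is injective on homology, and by symmetry it is an isomorphism.

  After a sequence of moves ending at a cable, we have a lift of the new torus
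  on which $\cL$ is trivial, and on which the free slits still have charge $a$.
  By Lemma~\ref{lem:lift}, it is the lift used to define $\CLG_n$.
\end{proof}

\begin{lem}
  \label{lem:twist}
  All cables of a given bridge diagram have the same homology.
\end{lem}

\begin{proof}
  Let $S$ be a slit, or the group of $n$ slits at the end of a bundle, and let
  $\tau_S$ be the half twist of a small disk around $S$. We must show that
  applying $\tau_S$ to the $\alpha$-ribbons alone has no effect. This is clear
  if $S$ is $\alpha$-free. In general, $(\tau_S \alpha, \beta)$ is
  diffeomorphic to $(\alpha, \tau_S^{-1} \beta)$. Moreover, if $S$ and $S'$ are
  the two ends of a ribbon or bundle, then a half twist at $S$ and a suitable
  half twist at $S'$ give the same trivial tangle. They therefore differ by
  isotopies and passing moves near that ribbon or bundle. By
  Lemma~\ref{lem:passing}, the twist can be moved along the chain to the
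  $\alpha$-free end.
\end{proof}

To \emph{stabilise} an exposed diagram, enlarge $Q$, draw a new $\alpha$-arc
from the $\alpha$-free end to a point outside the old disk without crossing
anything, and follow it by a short new $\beta$-arc. The result is again
exposed.

\begin{lem}
  \label{lem:stab}
  Stabilisation does not change the homology.
\end{lem}

\begin{proof}
  Cable the new arcs without twists. Each new $\beta$-circle meets the
  $\alpha$-circles in a single point, so every generator contains the set
  $\mathbf{w}$ of these $2n$ points. All regions at $\mathbf{w}$ are adjacent
  to the boundary, and the regions not adjacent to the boundary are the same as
  before. For an almost complex structure that is a product near $\Sym^k
  (\Sigma) \times \mathbf{w}$, the map $\x \mapsto \x \times \mathbf{w}$
  therefore identifies the moduli spaces, and it preserves $\nabla (\phi)$.

  Along $\Sym^k (\Sigma) \times \mathbf{w}$, the new form $\Omega$ differs from
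  the old one by a function with a continuous logarithm, and the new local
  system restricts to the old one by Lemma~\ref{lem:local}. In each chain, the
  two new ribbons share a slit and both their points. So when both have weight
  zero, the old and new $\alpha$-free slits have the same charge. Hence the
  balanced generators and their gradings correspond.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariance}]
  Collapse $\partial Q$ to a point $\infty$. A bridge diagram then gives a
  bridge sphere for $K$, marked at a point $\infty$ where $K$ crosses it
  downwards, and the arcs are shadows of the bridges that do not end at
  $\infty$. Stabilisation inserts a zigzag in $K$.

  Any two bridge spheres of $K$ become isotopic after zigzags are inserted, and
  a zigzag can be slid along $K$ from one intersection point to the next
  \cite{Bir76, Hay98}. To account for the marking, insert a zigzag between two
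  consecutive downward points, and mark its middle point. Sliding the zigzag
  two steps forwards, or two steps backwards, identifies the result with a
  stabilisation of the sphere marked at either one of those two points. So any
  two marked spheres become isotopic after zigzags are inserted away from
  $\infty$, and all these zigzags can be slid to the $\alpha$-free end.

  Finally, on the sphere, passing an arc over the omitted bridge is the same as
  passing it over all the others. Thus two exposed diagrams of $K$ have
  stabilisations that are related by diffeomorphisms, isotopies and passing
  moves. Each such move induces a sequence of similar moves on a cable, away
  from the free slits. We conclude by Lemmas~\ref{lem:passing}, \ref{lem:twist}
  and \ref{lem:stab}, noting that the first two do not require the diagram to
  be exposed.
\end{proof}

\section{The Euler characteristic}
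\label{sec:euler}

We recall $U_q (\mathfrak{sl}(2|1))$, presented with two odd simple roots $\s
\in \{\rr, \bb\}$. On a weight module, $K_\s$ acts in weight $\mu$ by $q^{(\mu,
\s)}$, and the odd operators $E_\s$ and $F_\s$ raise and lower the weight by
$\s$. The relations and the coproduct are
\begin{gather*}
  E_\s^2 = F_\s^2 = 0, \qquad E_\s F_{\s'} + F_{\s'} E_\s = \delta_{\s \s'}
  \frac{K_\s - K_\s^{-1}}{q - q^{-1}},\\
  \Delta E_\s = E_\s \otimes K_\s + 1 \otimes E_\s, \qquad \Delta F_\s = F_\s
  \otimes 1 + K_\s^{-1} \otimes F_\s.
\end{gather*}
The finite-dimensional weight modules form a ribbon category, which does not
depend on the choice of simple roots \cite{KhT91, Gee07}. We assign to a
positive crossing the braiding that satisfies
\begin{equation}
  \label{eqn:braiding}
  \xi \otimes v \mapsto q^{-(\mu, \lambda)} \, v \otimes \xi
\end{equation}
for $\xi$ of weight $\mu$ and $v$ an even highest weight vector of weight
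$\lambda$. (The opposite convention inverts $q$ and $p$.) By definition, $\LG_n
(K) \in \mathbb{Q} (q, p)$ is the scalar by which the zero-framed long knot
acts on the simple module of highest weight $n \lambda (a)$, which has
dimension $4n$. It tends to $1$ as $h \to 0$. It is invariant under $a \mapsto
-1 - a$, because interchanging $\rr$ and $\bb$ is an automorphism.

Let $V (c)$ be the simple module with an even highest weight vector $v_c$ of
weight $\lambda (c)$, and write $[c] = (q^c - q^{-c}) / (q - q^{-1})$. For $c
\in \pm a + \Z$, it has basis $v_c$, $F_\rr v_c$, $F_\bb v_c$, $F_\rr F_\bb
v_c$, and
\begin{equation}
  \label{eqn:relation}
  [c] \, F_\rr F_\bb v_c + [c + 1] \, F_\bb F_\rr v_c = 0,
\end{equation}
since both $E_\s$ annihilate the left-hand side. Its dual is $V (-1 - c)$.

\begin{prop}
  \label{prop:euler}
  For any cable $\cD$ of a bridge diagram of $K$, the sum $\sum_\x (-1)^{d
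  (\x)} q^{i (\x)} p^{j (\x)}$ over the balanced generators equals $\LG_n (K)$,
  up to sign and a monomial in $q$ and $p$.
\end{prop}

The sum is an intersection number of $\Tt_\alpha$ and $\Tt_\beta$ with
coefficients in $\cL$. To compute it, let $Q$ be a rectangle containing a row
of vertical slits. Let $Y_k^- \subset Y_k$ consist of the configurations with a
point on the bottom edge of either sheet, and set
\[
  \cH = \bigoplus_{k \geq 0} H_k (Y_k, Y_k^-; \cL).
\]
This space is graded by total weight and by the parity of $k$. Placing two
rectangles side by side defines an associative product $\xi \otimes \eta$,
because the rule \eqref{eqn:rule} involves no exchange between objects in
different rectangles. For a single slit, we write $v_c \in \cH$ for the empty
configuration with charge $c$.

Take $k$ paths in $\Sigma$, with ends on the bottom edges, whose projections to
$Q$ are disjoint. Their product is a cube, and a lift of this cube with a flat
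section defines a class in $\cH$. We use two rules for such classes.
\begin{itemize}
  \item \emph{Cutting.} If a path is homotoped, away from the other
    projections, until it touches the bottom edge, then the class is the sum of
    the classes given by its two halves.
  \item \emph{Folding.} If two of the paths are parallel across a strip in
    $\Sigma$, which projects injectively and misses the other projections, then
    the class is zero. Indeed, we may homotope the two paths together without
    meeting $\nabla$. The cube, its lift and its section are then invariant
    under an orientation-reversing reflection.
\end{itemize}

Define $F_\s \colon \cH \to \cH$ by taking the product, on the left, with the
\emph{arch} of colour $\s$. This is the path that runs up the left side of $Q$,
along the top, and down the right side. The section is normalised when the new
point is at the start of the arch. Let $\sigma$ denote parallel transport along
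the anticlockwise exchange of two adjacent slits; see Remark~\ref{rmk:moving}.
On a product, it acts only on the two factors involved.

\begin{lem}
  \label{lem:operators}
  We have $F_\s^2 = 0$ and $\sigma F_\s = F_\s \sigma$. If $\xi$ has weight
  $\mu$, then
  \begin{align*}
    F_\s (\xi \otimes \eta) & = F_\s \xi \otimes \eta + (-1)^{|\xi|} q^{-(\mu,
      \s)} \, \xi \otimes F_\s \eta,\\
    \sigma (\xi \otimes v_c) & = q^{-(\mu, \lambda (c))} \, v_c \otimes \xi,
  \end{align*}
  where in the second formula $\xi$ is a class for a single slit.
\end{lem}

\begin{proof}
  The first identity follows by folding, and the second holds because the
  exchange takes place inside the arch. For the third, cut the arch between the
  two rectangles. At the start of the second half, the new point has passed
  clockwise over objects of total weight $\mu$. For the fourth, move the empty
  slit over the top of $\xi$ and apply \eqref{eqn:rule}.
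\end{proof}

For a single slit, join its two ends to the bottom edge by disjoint arcs, the
upper one running along one side of the slit. Their preimages in $\Sigma$ are
two paths, called \emph{thimbles}. Let $W \subset \cH$ be the span of the
\emph{thimble classes}, which are given by all lifts of all products of zero,
one or two of these paths. A \emph{lasso} around an arc that starts on the
bottom edge is the boundary of a thin neighbourhood of that arc. Each thimble
is homotopic to either lift of the corresponding lasso.

\begin{lem}
  \label{lem:module}
  Products of thimble classes are linearly independent. There is an isomorphism
  $W \cong \bigoplus_c V (c)$ that preserves weights, the vectors $v_c$ and the
  operators $F_\s$. Under it, $\sigma$ acts on $W \otimes W$ by the braiding.
\end{lem}

\begin{proof}
  Join the branch points to the top edge by disjoint arcs, which meet the
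  previous arcs only at their common ends. Products of their preimages lift to
  compact cubes in $Y_k \setminus Y_k^-$. These \emph{dual cubes} are dual to
  the products of thimble classes under the intersection pairing, which proves
  independence.

  Write $W = W_0 \oplus W_1 \oplus W_2$ according to the number of points. Then
  $W_1$ has dimension two in each weight $\lambda (c) - \rr$, and $W_2$ has
  dimension one in each weight $\lambda (c) - \rr - \bb$. Cut the arch into
  lassos around the two thimbles. By folding, $F_\s$ takes a thimble class to a
  combination, with non-zero coefficients, of classes with one more thimble. So
  $F_\s$ preserves $W$, annihilates $W_2$, and maps $W_1$ onto $W_2$.

  The classes $F_\rr v_c$ and $F_\bb v_{c-1}$ have the same weight. Since
  $q^{2c} \neq 1$, their boundaries in $H_0 (Y_1^-; \cL)$ are non-zero, and
  they lie on the red and blue edges respectively. So these two classes form a
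  basis of that weight space of $W_1$. As $F_\s^2 = 0$, each of $F_\rr F_\bb
  v_c$ and $F_\bb F_\rr v_c$ then spans a weight space of $W_2$.

  To compare the two, intersect their boundaries with the hypersurface in
  $Y_2^-$ on which one point lies on the red bottom edge, and the other lies
  over the vertical ray from the top of the slit to the top edge. Trivialise
  $\cL$ there by the horizontal order red, blue, slit. For each class there are
  two intersections, with the red point at either end of its arch. In $F_\rr
  F_\bb v_c$, the red arch encloses the slit and the blue point, so the
  intersection number is $q^{-2c-2} - 1$. In $F_\bb F_\rr v_c$, it encloses
  only the slit, the orientation is reversed, and the blue point has first
  passed over the red one; so the number is $-q^{-1} (q^{-2c} - 1)$. These
  values give \eqref{eqn:relation}, and hence the isomorphism.

  Lastly, $V (c) \otimes V (c')$ is generated by $V (c) \otimes v_{c'}$ under
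  the $F_\s$. By Lemma~\ref{lem:operators} and \eqref{eqn:braiding}, the map
  $\sigma$ and the braiding agree on this subspace, and both commute with the
  $F_\s$.
\end{proof}

In particular, $W$ does not depend on which side of the slit the upper thimble
passes.

Next, consider a rectangle with two slits, joined by a horizontal ribbon. Let
$\Tt$ be the lift of its torus that has weight zero, with a fixed flat section
whose values are monomials. It is an \emph{infinite chain}, by which we mean a
possibly infinite combination of lifts of finitely many simplices. Cut the
lower circle, and then the upper one, between the slits. This shows that $\Tt$
is homologous to an infinite sum $\mathrm{cup}$ of products of thimble classes.
The coefficients of any such sum are recovered by pairing with the dual cubes.
Intersection with $\Tt$, using the inverse section, defines a functional
$\mathrm{cap}$ on $W \otimes W$.

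\begin{lem}
  \label{lem:cup}
  The components of $\mathrm{cup}$ and $\mathrm{cap}$ on $V (c) \otimes V (c')$
  vanish unless $c + c' = -1$. In that case, they are multiples of the
  coevaluation and the evaluation respectively.
\end{lem}

\begin{proof}
  The arch misses the ribbon, so $\mathrm{cap} \circ F_\s = 0$. We claim that
  $F_\s (\mathrm{cup}) = 0$ as well. Join the two long sides of the ribbon to
  the bottom edge by disjoint tails, and take a lasso around each side together
  with its tail. The lifts of these lassos that start in the sheet $\s$ are
  loops, homotopic to the two circles. Thus $\Tt$ is homologous to a sum of
  lifts of their product. The arch can be cut into parallel copies of the same
  two loops, and every resulting term vanishes by folding.

  The part of $W \otimes W$ with two points and weight zero consists of the
  four-dimensional zero weight spaces of the $V (c) \otimes V (-1 - c)$, and of
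  lines spanned by vectors $F_\s v_c \otimes F_\s v_{c'}$. Such a vector equals
  $F_\s (v_c \otimes F_\s v_{c'})$, and the operator of the other colour does
  not annihilate it. So neither $\mathrm{cap}$ nor $\mathrm{cup}$ has a
  component on these lines.

  Let $c' = -1 - c$. The module $V (c) \otimes V (c')$ is generated by $v_c
  \otimes V (c')$ under the $F_\s$. Hence a functional of weight zero that
  vanishes on the images of the $F_\s$ is determined by its value on $v_c
  \otimes F_\rr F_\bb v_{c'}$. Dually, a vector of weight zero that is
  annihilated by the $F_\s$ is determined by its coefficient of $F_\rr F_\bb
  v_c \otimes v_{c'}$. The evaluation and coevaluation are non-zero examples.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:euler}]
  By Lemmas~\ref{lem:passing} and \ref{lem:twist}, we may assume that the slits
  form a row, as follows. From left to right, there are the $n$ $\beta$-free
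  slits and then $nm$ horizontal $\beta$-ribbons, each with its negative slit
  on the left. The $\alpha$-ribbons are the image, under a braid $B$ of
  vertical slits, of $nm$ horizontal ribbons, each with its positive slit on
  the left, followed by the $n$ $\alpha$-free slits. Then the intersection
  number of $\Tt_\alpha$ and $\Tt_\beta$ is
  \begin{equation}
    \label{eqn:pairing}
    \pm \bigl( (v_a^*)^{\otimes n} \otimes \mathrm{cap}^{\otimes nm} \bigr)
    \circ B \, \bigl( \mathrm{cup}^{\otimes nm} \otimes v_a^{\otimes n} \bigr),
  \end{equation}
  where $v_a^*$ denotes the coefficient of $v_a$. The infinite sums cause no
  difficulty. The chains that we use on the $\alpha$ side are supported on the
  $\Lambda_\alpha$-orbit of a compact set, and $\Tt_\beta$ is the
  $\Lambda_\beta$-orbit of a compact set. By \eqref{eqn:lattices}, these orbits
  have compact intersection.

  Following each chain from a free end, Lemma~\ref{lem:cup} shows that only one
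  summand contributes to \eqref{eqn:pairing}: that in which all positive slits
  carry $V (a)$ and all negative slits carry $V (-1 - a)$. There,
  $\mathrm{cup}$ and $\mathrm{cap}$ are $\kappa$ and $\kappa'$ times the
  coevaluation and the evaluation, for universal constants $\kappa, \kappa'$.
  By Lemma~\ref{lem:module}, the number \eqref{eqn:pairing} is $\pm (\kappa
  \kappa')^{nm}$ times the eigenvalue on $v_a^{\otimes n}$ of $n$ parallel
  copies of the long knot, each coloured by $V (a)$, with some twisting. Since
  $v_a^{\otimes n}$ is a highest weight vector of weight $n \lambda (a)$, this
  eigenvalue is $\LG_n (K)$ times a monomial in $q$, $p$ and $q^{a^2}$.

  When $n = m = 1$ and $B$ is trivial, there is a single generator, and $K$ is
  the unknot. So $\pm \kappa \kappa'$ is such a monomial too. The two sides of
  the proposition therefore differ by a signed monomial, in which $q^{a^2}$
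  cannot occur, as both lie in $\mathbb{Q} (q, p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\HLG_n (K) = \HLG_n (\cD)$, where $\cD$ is a cable of an exposed diagram
  of $K$. Since $\LG_n (K) \neq 0$, Proposition~\ref{prop:euler} gives a unique
  way to fix $i$, $j$ and the parity of $d$ so that the Euler characteristic is
  exactly $\LG_n (K)$. The isomorphisms of Proposition~\ref{prop:invariance}
  necessarily respect this normalisation.
\end{proof}

\begin{rmk}
  The trefoil has a bridge diagram with $m = 1$, whose cable for $n = 1$ has
  thirteen generators. Four of them cancel in pairs in the Euler
  characteristic, and the other nine give
  \[
    1 - t_0 - t_1 + t_0^2 + 2 t_0 t_1 + t_1^2 - t_0^2 t_1 - t_0 t_1^2,
  \]
  which is the known value of the Links--Gould invariant.
\end{rmk}

\section{The spectral sequence to knot Floer homology}
\label{sec:ss}

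We now restore the disks that meet the anti-diagonal. By Lemma~\ref{lem:ij},
the balanced generators span a direct summand of the sutured Floer complex of
$M$, graded by $j$ and filtered by $i$. The associated graded complex is
$\CLG_n (\cD)$. Theorem~\ref{thm:ss} thus follows from the next statement,
whose first step is the computation in \cite{GW10}.

\begin{prop}
  \label{prop:limit}
  The homology of this summand with respect to $\partial$ is $\HFKh (K) \otimes
  \HFKh (K)$, with $j = 2n (A + A')$.
\end{prop}

\begin{proof}
  A tubular neighbourhood of the long knot that contains all $2n$ strands lifts
  to a product in $M$. Its complement lifts to two copies of the exterior of
  $K$, each with two meridional sutures. The three pieces are separated by two
  product annuli, whose boundaries are homologically essential in the top and
  bottom of $M$. Decomposing along such annuli preserves sutured Floer
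  homology, compatibly with relative $\mathrm{Spin}^c$ structures
  \cite[Lemma~8.9]{Juh08}, \cite{Juh10}. So
  \[
    \SFH (M) \cong \HFKh (K) \otimes \HFKh (K),
  \]
  and the relative grading by $H_1 (M)$ is $(A + A') \, \mathfrak{m}$, where
  $\mathfrak{m}$ is a meridian of $K$ in the red copy.

  For each chain, the band between its two strands lifts to an annulus in $M$,
  which meets $\Sigma$ in the waists of that chain. Let $\x$ be balanced, and
  let $\epsilon (\x, \y) \in H_1 (M)$ be the usual difference class. By
  \eqref{eqn:lattices}, $\y$ is balanced exactly when $\epsilon (\x, \y)$ has
  zero intersection with these $n$ annuli. The meridian $\mathfrak{m}$ misses
  them. Hence the balanced summand carries either all of $\SFH (M)$ or none of
  it. Its total Euler characteristic is the value of $\LG_n (K)$ at $q = p =
  1$, which is $1$, so it carries all of it.

  At $q = 1$, the holonomy of $\cL$ around a loop depends only on its class in
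  $H_1 (\Sigma)$. It is trivial on loops in $\Tt_\alpha$ and $\Tt_\beta$, and
  equals $p^{2n}$ on $\mathfrak{m}$, which is a red loop around $n$ positive
  slits. Thus $j = j_0 \pm 2n (A + A')$ for some constant $j_0$; the sign is
  immaterial, by the symmetry of $\HFKh (K)$. The involution $\iota$ preserves
  the Heegaard diagram and acts on $H_1 (M)$ by $-1$. It therefore induces a
  symmetry of $\SFH (M)$ that reflects $j$, necessarily about $j_0$, and the
  Euler characteristic is symmetric about $j_0$ up to sign. But this Euler
  characteristic is $\LG_n (K)$ at $q = 1$, which is non-zero and invariant
  under $p \mapsto p^{-1}$. So $j_0 = 0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  The first two statements follow from Theorem~\ref{thm:ss}, since $\HFKh (K,
  \pm g (K)) \neq 0$ \cite{OS04c}. They show that $\dim \HLG_n (K) > 1$ when $g
  (K) > 0$. The unknot has an exposed diagram with $m = 1$ and no crossings,
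  whose untwisted cable has exactly one generator.
\end{proof}

\end{document}
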